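\documentclass[twocolumn,pre]{revtex4}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{{\cal L}}
\newcommand{\CC}{{\cal C}}
\newcommand{\XX}{{\cal X}}

\begin{document}

\title{Equilibration of isolated quantum systems within a size-independent time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that local observables of isolated quantum spin systems
equilibrate within a time that does not grow with the number of spins.
The Hamiltonian is any short-range one, in any dimension, with
arbitrarily weak static noise in its couplings.
The initial state is any state whose free energy exceeds the
thermal value by a bounded amount.
Nothing is assumed about energy gaps, eigenstates, ergodicity, or the
decay of correlations.
In the infinite system, the temporal variance vanishes exactly, with
probability one.
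In chains, macroscopic observables come to rest at an explicit rate
without any bound on the initial free energy.
\end{abstract}

\maketitle

The equilibration of isolated many-body systems is well understood
as long as time is no object.
Reimann \cite{rei08} proved that, for non-degenerate energy gaps, the
variance of an expectation value over all times is at most
$\Delta_A^2\sum_n\rho_{nn}^2$, where $\Delta_A$ is the range of the
observable and the $\rho_{nn}$ are the level populations.
This leaves open how long one has to wait, and the general finite-time
version \cite{sho12} requires times that are exponentially large in the
particle number $N$.
Two questions remain \cite{wil18}:
Does one and the same waiting time suffice for arbitrarily large $N$?
Can this be proved for generic local interactions, without
hypotheses about their spectra?
We answer both affirmatively for local observables and
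for all preparations with a bounded cost in free energy.

Consider $N=L^d$ spins $1/2$ in a cube $\Lambda\subset\mathbb{Z}^d$,
with $\hbar=1$ and Hamiltonian
\begin{equation}
H=\sum_P J_P\,P \ .
\label{H}
\end{equation}
Here $P$ runs over the Pauli strings in $\Lambda$, i.e., the products of
Pauli matrices on $|P|\geq1$ distinct sites.
The observable $A$ is a fixed Hermitian operator on finitely many sites,
with zero and unit chosen so that $\|A\|\leq1/2$.
Its translate by $x$ is $A_x$, and the measured signal is
$f(t):=\tr\{\rho(t)A_x\}$ with $\rho(t)=e^{-iHt}\rho(0)e^{iHt}$.
An overbar denotes the average over $0\leq t\leq T$.
Given a waiting time $T_1\leq T$, we put
$\rho_{eq}:=T_1^{-1}\int_0^{T_1}\rho(t)\,dt$ and study
\begin{equation}
\sigma_T^2:=\overline{[f(t)-\tr\{\rho_{eq}A_x\}]^2}\ ,\qquad
v_T^2:=\overline{\dot f(t)^2}\ .
\label{sv}
\end{equation}

The assumptions of \cite{rei08} cannot make these quantities small
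at an $N$-independent $T$.
Take independent spins in a uniform field, all of them thermal except
for the observed one, which starts transverse to the field.
Then $f(t)$ is a pure cosine.
A generic perturbation of norm $1/N$ makes all gaps non-degenerate,
and all populations are exponentially small.
Yet the oscillation survives for a time of order $N$.
A notion of ``generic'' is needed which persists as $N\to\infty$.

Our first assumption is therefore that every coupling is slightly
imperfect:
\begin{equation}
J_P=J^0_P+\epsilon_P\,g_P
\label{noise}
\end{equation}
for strings of diameter at most $R\leq\infty$, and $J_P=0$ for all
others.
The $g_P$ are independent, with a common distribution on $[-1,1]$
that has no atoms.
They are drawn once and do not change in time.
The amplitudes $\epsilon_P$ and certain bounds $b_P$ are fixed,
invariant under translations of $P$, and satisfy
\begin{equation}
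\epsilon_P>0,\quad |J_P^0|+\epsilon_P\leq b_P,\quad
\sum_{P\ni0}b_P\,e^{a|P|}<\infty
\label{b}
\end{equation}
for some $a>0$, where the sum is over the strings acting on the origin.
Otherwise the background $J^0$ is arbitrary.
It may be integrable or not, clean or disordered, and may vary with $L$.
The $\epsilon_P$ may be as small, and decay as fast, as one likes.
We write $\EE$ for the average over the $g_P$ and over the position $x$,
taken uniformly among those for which $A_x$ fits into $\Lambda$.
In (\ref{sv}) the signal belongs to one sample and one position;
it is not averaged over either.

Our second assumption concerns the preparation.
Fix $0<\beta<\infty$ and $S_0<\infty$, and let
$\rho_\beta:=e^{-\beta H}/\tr\,e^{-\beta H}$.
We call $\rho(0)$ admissible if
\begin{equation}
\tr\{\rho(0)[\ln\rho(0)-\ln\rho_\beta]\}\leq S_0 \ .
\label{adm}
\end{equation}
The left side is $\beta$ times the excess free energy.
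Examples are a subsystem of any fixed size in an arbitrary state,
coupled with any strength to the thermal remainder,
and the Gibbs state of $H+V$ with $2\beta\|V\|\leq S_0$.
The state may depend on $H$ and $x$, and may be chosen so as to
delay equilibration as much as possible.

We begin by reducing (\ref{sv}) to a property of the thermal state.
With the eigenvectors $|n\rangle$ and eigenvalues $E_n$ of $H$, define
\begin{eqnarray}
d\mu(\nu)&:=&\sum_{m,n}\langle n|\rho_\beta|n\rangle\,
|\langle m|A_x|n\rangle|^2\,\delta(\nu-E_m+E_n)\,d\nu ,
\nonumber\\
Q(T)&:=&\sup_{\nu_0}\int_{[\nu_0,\,\nu_0+1/T]}\nu^2\,d\mu(\nu)\ .
\label{Q}
\end{eqnarray}
The mass of $\mu$ is at most $1/4$, and $Q$ is non-increasing.
Moreover, $\|[H,A_x]\|\leq c$ and $Q\leq c^2$, where $c$ is
$\sum_{P\ni0}b_P$ times the number of sites on which $A$ acts.

For a real function $\phi$ with $|\phi|\leq1$, let
$\hat\phi(\nu):=\overline{\phi(t)e^{i\nu t}}$.
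On any interval $I$ of length $1/T$ we have
$\max_I|\hat\phi|^2\leq T\int_I|\hat\phi|^2+2\int_I|\hat\phi\hat\phi'|$
\cite{gal67}.
By Plancherel's theorem, $\int|\hat\phi|^2\leq2\pi/T$ and
$\int|\hat\phi'|^2\leq2\pi T$.
Summing over a partition of the real line gives
\begin{equation}
\int|\hat\phi(\nu)|^2\,\nu^2\,d\mu(\nu)\leq6\pi\,Q(T)\ .
\label{sieve}
\end{equation}

Next, let $X$ be Hermitian with $\|X\|\leq1$ and
$\tr\{\rho_\beta X^2\}\leq\gamma<1$.
The projector onto $|X|>\gamma^{1/4}$ has probability at most
$\gamma^{1/2}$ in the state $\rho_\beta$.
Let $r$ be its probability in an admissible state.
Since a measurement cannot increase the relative entropy (\ref{adm}),
we have $r\ln\gamma^{-1/2}-\ln2\leq S_0$, and hence
\begin{equation}
\tr\{\rho(0)X\}\leq\psi(\gamma):=
\min\Big\{1,\ \gamma^{1/4}+\frac{2(S_0+1)}{\ln(1/\gamma)}\Big\}.
\label{psi}
\end{equation}
For $\gamma\geq1$ we put $\psi:=1$.
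Note that $\psi$ is non-decreasing and tends to zero with $\gamma$.

Writing $A_x(t):=e^{iHt}A_xe^{-iHt}$, we first choose
$\phi=\dot f/c$ and $X=\overline{\phi(t)\dot A_x(t)}/c$.
Then $\tr\{\rho(0)X\}=v_T^2/c^2$, while $c^2\,\tr\{\rho_\beta X^2\}$
is the left side of (\ref{sieve}). Thus
\begin{equation}
v_T^2\leq c^2\,\psi\big(6\pi Q(T)/c^2\big)\ .
\label{vb}
\end{equation}
Second, we choose $\phi=f-\tr\{\rho_{eq}A_x\}$ and
\[
X=\overline{\phi(t)A_x(t)}-\frac{\overline\phi}{T_1}\int_0^{T_1}A_x(t)\,dt\ .
\]
Now $\|X\|\leq1$, $\tr\{\rho(0)X\}=\sigma_T^2$, and
$\tr\{\rho_\beta X^2\}=\int|G|^2d\mu$ with
$G(\nu):=\hat\phi(\nu)-\overline\phi\,T_1^{-1}\int_0^{T_1}e^{i\nu t}dt$.
As $G(0)=0$ and $|G'|\leq T$, we have $|G|\leq\min\{2,|\nu|T\}$.
For $|\nu|>\theta$ we instead apply (\ref{sieve}) to each of the two
terms in $G$. For every $\theta>0$ this yields
$\sigma_T^2\leq\psi(\gamma)$ with
\begin{equation}
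\gamma=\int_{|\nu|\leq\theta}\min\{4,\nu^2T^2\}\,d\mu
+\frac{24\pi\,Q(T_1)}{\theta^2}\ .
\label{sb}
\end{equation}

The real task is to show that $Q(T)$ becomes small, uniformly in $N$.
To this end we pass to infinite systems, using the following standard
facts \cite{bra}.
Let $J=(J_P)$ be any couplings on $\mathbb{Z}^d$ with $|J_P|\leq b_P$.
By (\ref{b}), they generate a dynamics $\alpha_t$ on the norm closure
of the local operators, and the local operators form a core for its
generator $X\mapsto\dot X$.
For local $X$, the operator $\dot X$ is norm continuous in $J$
(product topology), and hence so is $\alpha_t(X)$, locally uniformly
in $t$.
The pairs $(J,\omega)$ in which $\omega$ is a KMS state of $\alpha_t$ at
inverse temperature $\beta$ form a compact metrizable space $\XX$,
with the weak$^*$ topology on states.

Each pair has a separable GNS Hilbert space with cyclic vector $\Omega$.
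The observables generate a von Neumann algebra $M$, to which
$\omega=\langle\Omega,\cdot\,\Omega\rangle$ and $\alpha_t$ extend, and
$X\Omega=0$ implies $X=0$ for $X\in M$.
The Liouvillian $\LL$ is defined by $e^{it\LL}X\Omega=\alpha_t(X)\Omega$.
There is an antiunitary involution $\CC$ such that $\CC M\CC$ is the
commutant of $M$, $\CC\Omega=\Omega$, and
\begin{equation}
\CC\,e^{-\beta\LL/2}X\Omega=X^\dagger\Omega\qquad(X\in M)\ .
\label{mod}
\end{equation}
Finally, we need Araki's perturbation theory \cite{bra,der03}.
For Hermitian $V$, the normalized vector proportional to
$e^{-\beta(\LL+V)/2}\Omega$ is again cyclic, with the same $\CC$.
It defines a KMS state $\omega^V$ for the dynamics perturbed by $V$,
whose Liouvillian is $\LL+V-\CC V\CC$.
In a finite system, $\omega^V$ is the Gibbs state of $H+V$.

For local $X$, the smoothed operator
$X^{(n)}:=\sqrt{n/\pi}\int e^{-nt^2}\alpha_t(X)\,dt$
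has an entire time evolution, which is norm continuous in $J$. It obeys
\begin{equation}
\|X^{(n)}-X\|\leq\frac{\|\dot X\|}{\sqrt n}\ ,\quad
\|\alpha_{is}(X^{(n)})\|\leq e^{ns^2}\|X\|\ .
\label{smooth}
\end{equation}
It follows that $\omega^{\lambda P}$ depends continuously on
$(J,\omega,\lambda)$ \cite{fcont}.

A finite system is itself a point of $\XX$: we set all couplings not
contained in $\Lambda$ to zero, complete $\rho_\beta$ by the trace state
outside $\Lambda$, and shift $x$ to the origin.
The average $\EE$ thereby becomes a probability measure on $\XX$.
Take any sequence of systems with $L,R\to\infty$ and arbitrary
backgrounds.
A subsequence of these measures converges weakly to some $\kappa$,
a metastate in the sense of \cite{aiz90}.
It has two properties.

First, $\kappa$ is translation invariant, because a fixed shift changes
the distribution of $x$ by $O(1/L)$.

Second, fix a string $P$.
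With probability tending to one, it lies in the shifted cube and carries
noise.
That noise variable $g$ is independent of the pair $(J,\omega)$ obtained
by setting $g=0$.
The actual pair arises from the latter by adding $\lambda=\epsilon_Pg$
to $J_P$ and replacing $\omega$ by $\omega^{\lambda P}$.
Since this map is continuous, the description survives the limit along
a further subsequence.
Thus, {\em for each $P$, a sample from $\kappa$ is a random pair
$(J,\omega)$ perturbed by $\lambda P$, where $\lambda$ is independent
of that pair and has no atoms.}

We now determine what this does to the eigenvalues of $\LL$.
Fix $(J,\omega)$ and $P$, and put $K:=P-\CC P\CC$.
We claim that, for all but countably many $\lambda$,
any two unit eigenvectors $\xi,\chi$ of $\LL+\lambda K$ with a
common eigenvalue satisfy
\begin{equation}
\langle\xi,K\xi\rangle=\langle\chi,K\chi\rangle\ .
\label{hf}
\end{equation}
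Otherwise, choose a violating pair $\xi,\chi$, with eigenvalue $\nu$,
for each of uncountably many $\lambda$.
An uncountable subset of a separable metric space contains one of its
accumulation points.
So among our triples there is a convergent sequence
$(\lambda_k,\xi_k,\chi_k)\to(\lambda,\xi,\chi)$ with
$\lambda_k\neq\lambda$, whose limit is also one of the triples.
The eigenvalue equations give
\[
(\nu_k-\nu)\,\langle\xi,\xi_k\rangle
=(\lambda_k-\lambda)\,\langle\xi,K\xi_k\rangle\ .
\]
Hence $(\nu_k-\nu)/(\lambda_k-\lambda)$ tends to $\langle\xi,K\xi\rangle$.
By the same argument it tends to $\langle\chi,K\chi\rangle$,
a contradiction.

The second property of $\kappa$ and Fubini's theorem \cite{fmeas} now
show that, for $\kappa$-almost every pair, (\ref{hf}) holds for the
eigenvectors of its own Liouvillian $\LL$, and for all the countably
many $P$ at once.
In the next three paragraphs we fix such a pair.

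Say that $B\in M$ has frequency $\nu$ if $\alpha_t(B)=e^{i\nu t}B$.
Then $\LL B\Omega=\nu B\Omega$, and the KMS condition reads
\begin{equation}
\omega(XB)=e^{\beta\nu}\,\omega(BX)\qquad(X\in M)\ .
\label{kms}
\end{equation}
The operators of frequency zero form the algebra $M_0$ of conserved
quantities.
By uniqueness of the polar decomposition $B=u|B|$, the partial isometry
$u$ has frequency $\nu$ as well.
For any such $u\neq0$, the projections $p:=u^\dagger u$ and
$q:=uu^\dagger$ are conserved, and (\ref{kms}) gives
\begin{equation}
\omega(p)=e^{\beta\nu}\omega(q)\ ,\quad
\langle u\Omega,Pu\Omega\rangle=e^{\beta\nu}\omega(qP)\ .
\label{pq}
\end{equation}
From (\ref{mod}) we get $\CC p\Omega=p\Omega$, so that
\[
\langle u\Omega,\CC P\CC u\Omega\rangle
=\langle p\Omega,\CC P\Omega\rangle
=\langle P\Omega,p\Omega\rangle=\omega(pP)\ .
\]
The expectation of $K$ in the normalized vector
$u\Omega/\sqrt{\omega(p)}$ is therefore $\omega(D_uP)$, where
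\begin{equation}
D_u:=\frac{q}{\omega(q)}-\frac{p}{\omega(p)}\ .
\label{D}
\end{equation}
Let $u'\neq0$ be another partial isometry of frequency $\nu$.
By (\ref{hf}), the vector $(D_u-D_{u'})\Omega$ is orthogonal to all
$P\Omega$. It is also orthogonal to $\Omega$, and thus vanishes.
Hence {\em $D_u$ depends only on the frequency of $u$.}

This severely restricts the operators $B$ of frequency $\nu\neq0$.
Let $\{p_i\}$ be a maximal family of mutually orthogonal minimal
projections of $M_0$. It is countable and may be empty.
Put $p_*:=1-\sum_ip_i$. We claim that
\begin{equation}
Bp_*=0\ ,\qquad p_iBp_i=0\ .
\label{struct}
\end{equation}
If $Bp_*\neq0$, its polar part $u$ has $p\leq p_*$.
No conserved projection below $p_*$ is minimal.
By splitting $p$ repeatedly and keeping the lighter part, we find
conserved projections $0\neq p'\leq p$ with arbitrarily small
$\omega(p')$.
Each $up'$ is a partial isometry of frequency $\nu$, so that
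(\ref{pq}), (\ref{D}), and the triangle inequality imply
\[
\|D_u\|=\|D_{up'}\|\geq|e^{\beta\nu}-1|/\omega(p')\ .
\]
The right side is unbounded, which is impossible.
If $p_iBp_i\neq0$, its polar part has $p=q=p_i$ by minimality,
and this contradicts (\ref{pq}). So (\ref{struct}) is proved.

Let $\Pi_\nu$ project onto the eigenspace of $\LL$ for $\nu$,
and define the oscillating weight of $A_y$ by
\[
w_y:=\sum_{\nu\neq0}\|\Pi_\nu A_y\Omega\|^2\ .
\]
By the mean ergodic theorem, $\overline{e^{-i\nu t}\alpha_t(A_y)}$
converges strongly, as $T\to\infty$, to an operator $B\in M$ of
frequency $\nu$ with $B\Omega=\Pi_\nu A_y\Omega$.
Equation (\ref{kms}) for $p_i$, together with (\ref{struct}), gives
\[
\|B\Omega\|^2=\sum_i\|Bp_i\Omega\|^2
=\sum_i\|\Pi_\nu(1-p_i)A_yp_i\Omega\|^2\ .
\]
Summing over $\nu\neq0$, we obtain
\begin{equation}
w_y\leq\sum_i\|(1-p_i)A_yp_i\Omega\|^2\ .
\label{w}
\end{equation}
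The $i$-th term is at most $\omega(p_i)$, and also at most
$\|[A_y,p_i]\Omega\|^2$.
The latter tends to zero as $|y|\to\infty$.
Indeed, by Kaplansky's density theorem there is a local $X$ with
$\|X\|\leq1$ for which $Z:=p_i-X$ has $\|Z\Omega\|$ as small as we wish.
For large $|y|$ we have $[A_y,p_i]=[A_y,Z]$.
By (\ref{mod}), $A_y^{(n)}\Omega=\CC\alpha_{i\beta/2}(A_y^{(n)})\CC\Omega$,
and the operator on the right commutes with $Z$.
With (\ref{smooth}) we get
\[
\|[A_y,Z]\Omega\|\leq(1+e^{n\beta^2/4})\,\|Z\Omega\|+2c/\sqrt n\ ,
\]
which is small if we choose first $n$ and then $X$.
Dominated convergence in (\ref{w}) shows that $w_y\to0$ as
$|y|\to\infty$.

So $w_y\to0$ holds $\kappa$-almost surely, with $0\leq w_y\leq1$.
But $\int w_y\,d\kappa$ does not depend on $y$, by the first property of
$\kappa$. It must therefore be zero.
The argument applies to every local observable, in particular to each
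$P/2$, and the vectors $\Omega$, $P\Omega$ span a dense subspace.
We conclude that
\begin{equation}
\LL\ \mbox{has no eigenvalue}\ \nu\neq0,\quad\kappa\mbox{-almost surely.}
\label{noev}
\end{equation}
By Wiener's theorem, {\em in the infinite system the temporal variance
is exactly zero for every observable in $M$ and every normal initial
state} \cite{fwie}.
If the background is a fixed translation invariant one and $R=\infty$,
the couplings under $\kappa$ are just those of (\ref{noise}).
Whenever the KMS state is unique, (\ref{noev}) is then a statement about
that state, for almost every realization of the noise.

It remains to return to finite systems.
On $\XX$, the spectral measure of $\LL$ in the vector $A\Omega$ extends
the measure $\mu$ of (\ref{Q}).
The Fourier transform of $\nu^2d\mu$ is $\omega(\dot A\,\alpha_t(\dot A))$,
which is continuous on $\XX$.
By L\'evy's theorem, $\nu^2d\mu$ is weakly continuous on $\XX$,
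and so $Q(T)$ is upper semicontinuous \cite{fusc}.
As $T\to\infty$, $Q(T)$ decreases to the largest atom of $\nu^2d\mu$,
which by (\ref{noev}) is almost surely zero.
This implies
\begin{equation}
\sup_{J^0}\,\EE\,Q(T)\to0\quad\mbox{as}\quad T,L,R\to\infty\ ,
\label{Q0}
\end{equation}
with no relation required between $T$, $L$, and $R$.
For if $\EE\,Q(T_k)\geq\zeta>0$ along a sequence of systems with
$T_k,L_k,R_k\to\infty$, then monotonicity and semicontinuity would give
$\int Q(T)\,d\kappa\geq\zeta$ for every $T$, with $\kappa$ a limit of
that sequence.

Together with (\ref{vb}), this settles $v_T$.
To treat $\sigma_T$, prescribe an accuracy $\eta>0$ and any function
$\Theta(T)\geq T$, for instance $e^T$.
Choose $\zeta>0$ so that $\EE\gamma\leq3\zeta$ implies
$\EE\psi(\gamma)\leq\eta^4$ for every random variable $\gamma\geq0$.
Starting from $\theta_1:=1$, use (\ref{Q0}) to pick $\tau_k\geq1$ with
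$24\pi\,\EE\,Q(\tau_k)\leq\zeta\theta_k^2$ for all sufficiently large
$L$ and $R$, and set
$\theta_{k+1}:=\min\{\theta_k/2,\sqrt\zeta/\Theta(\tau_k)\}$.
The shells $\theta_{k+1}<|\nu|\leq\theta_k$ are disjoint.
Hence, for each $L$, $R$, and $J^0$, one of the first
$\lceil1/\zeta\rceil$ shells has expected weight at most $\zeta$ under
the measure $4\mu$.
For this $k$, take $T_1=\tau_k$ and $\theta=\theta_k$ in (\ref{sb}).
The largest value of $\gamma$ for $T_1\leq T\leq\Theta(T_1)$ then has
expectation at most $3\zeta$.
Only finitely many $\tau_k$ and thresholds for $L,R$ are involved,
and none of them depends on the system.

We have thus proved our main result.
{\em Under the assumptions (\ref{noise}), (\ref{b}), and (\ref{adm}),
for every $\eta>0$ and every function $\Theta$ there are numbers $T_*$
and $L_*$ with the following property.
For all $L,R\geq L_*$ and every background, there is a waiting time
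$T_1$ with $1\leq T_1\leq T_*$ such that}
\begin{eqnarray}
\EE\ \sup_{\rho(0)}\ \sup_{T_1\leq T\leq\Theta(T_1)}\sigma_T^2
&\leq&\eta^4\ ,
\label{main1}\\
\EE\ \sup_{\rho(0)}\ \sup_{T\geq T_*}\ v_T^2&\leq&\eta^4\ ,
\label{main2}
\end{eqnarray}
{\em where $\rho(0)$ runs over all admissible states.
The numbers $T_*$ and $L_*$ depend on $\eta$, $\Theta$, $A$, $\beta$,
$S_0$, $d$, the $b_P$, the $\epsilon_P$, and the noise distribution,
but not on $N$, $R$, or $J^0$.}

By the inequalities of Markov and Chebyshev, (\ref{main1}) has the
following consequence for all but a fraction $\eta$ of the samples and
positions. For every admissible $\rho(0)$ and every $T$ in the stated
range,
\begin{equation}
\mbox{Prob}\Big(\big|\tr\{\rho(t)A_x\}-\tr\{\rho_{eq}A_x\}\big|\geq\eta\Big)
\leq\eta\ ,
\label{cheb}
\end{equation}
with $t$ uniformly distributed in $[0,T]$.
This has the form of Reimann's estimate, with the infinite time axis
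replaced by an interval whose length does not grow with $N$.
At any given accuracy, a fixed finite range $R$ suffices.

The admissible states are mapped onto each other by the time evolution.
The same bounds therefore hold, simultaneously, for windows that begin
at any later instant, with $\rho_{eq}$ computed from the beginning of
the window.
They limit the duration of each single departure from the current
equilibrium value, and not merely the total frequency of such departures.

The function $\Theta$ expresses, in the finitary manner of \cite{tao08},
that the equilibrium value persists for as long as one cares to prescribe.
We do not assert that it equals the infinite-time average of the finite
system, which may be reached through processes whose time scale diverges
with $N$, such as tunneling between phases.
What (\ref{main2}) guarantees, up to infinite times, is that any such
later change is a slow drift.
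Because (\ref{Q0}) rests on compactness, we obtain no numerical value
for $T_*$.
The example below (\ref{sv}) shows that no value can be uniform in the
strength of the noise.

Many authors have sharpened the infinite-time bound of
\cite{rei08}: its constants and hypotheses \cite{lin09}, its tails
\cite{rid23}, and its application to local quenches \cite{far17}.
Its gap condition holds for almost all local Hamiltonians \cite{hua21}.
These results reach exponentially small variances, and several of them
cover preparations with an extensive excess free energy, but none gives
a size-independent time.
Short times have been proved for free models \cite{cra08} and for
Haar-random observables or eigenbases \cite{haar}.
Closest to (\ref{main1}) is the work of Garc\'ia-Pintos et al.\ \cite{gar17}
on a small system in a thermal bath, and its continuation in \cite{alh20}.
There the time is independent of the bath size, provided a weighted
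distribution of energy gaps has no sharp peaks.
Vikram \cite{vik26} and \'Cwikli\'nski \cite{cwi26} likewise bound
equilibration by autocorrelation functions, and the latter verifies the
required decay in two specially constructed families.
Our steps (\ref{Q})--(\ref{sb}) are a variant of this known reduction.
The new ingredient is (\ref{Q0}), which proves the absence of sharp
peaks instead of assuming it.

Operators of a definite frequency are a well-known obstacle to
equilibration \cite{buc23}.
It is also known that a KMS state without nontrivial conserved quantities
admits none with $\nu\neq0$ \cite{jak01,mar23}, and our proof of the
second relation in (\ref{struct}) is that argument.
Marrakchi and Vaes \cite{mar23} showed that such states are generic, in
the sense of Baire, on type III$_1$ factors.
This gives no information on probabilities for random local interactions,
where conserved quantities may well be present.
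The idea behind (\ref{hf}), that coinciding gaps respond differently to
a perturbation, is the usual reason for regarding non-degenerate gaps as
generic in finite systems \cite{rei10}.
The first relation in (\ref{struct}) can be read as a general form of the
dephasing by distant conserved quantities that is familiar from
many-body localization \cite{ser14}.

Whether the equilibrium value is the thermal one is a separate question,
but (\ref{D}) restricts the possible answers.
At $\nu=0$, comparison with $u=1$ gives $D_u=0$, and hence
$u^\dagger u=uu^\dagger$ for every conserved partial isometry.
If a projection $p\in M_0$ did not commute with all of $M_0$, the polar
part of some $(1-p)Xp\neq0$ with $X\in M_0$ would violate this.
So {\em almost surely all conserved quantities of the infinite system
commute}.
By \cite{fwie}, the equilibrium state retains nothing of a normal
initial state except the classical joint distribution of these quantities.
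All normal states thermalize precisely if $M_0$ is trivial.
We do not decide when this happens; equilibration holds either way.

For chains, a different and elementary argument removes the restriction
(\ref{adm}) in the case of macroscopic observables.
Let $d=1$, let $R$ be finite (nearest neighbors suffice), and let the
$g_P$ have a density $h\in C^1(\mathbb{R})$ with $\int h'^2/h<\infty$.
Let $\rho(0)$ be any state that does not depend on the noise, and let
$F(t)$ be the mean of $\tr\{\rho(t)A_x\}$ over $x$.

Fix $t\geq1$, and let $H_x$ contain only the strings within a distance
$\ell$ of $A_x$.
If $\ell$ is a sufficiently large multiple of $t$, the Lieb-Robinson bound
\cite{lie72} shows that replacing $H$ by $H_x$ changes $\dot A_x(t)$ by
$O(e^{-t})$ in norm.
The resulting signal $f_x$, at fixed $\ell$, depends on time and couplings
only through $O(t)$ products $tJ_P$.
Thus $t\dot f_x=\sum_PJ_P\,\partial f_x/\partial J_P$.
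Averaging over the noise at fixed $x$ and integrating by parts gives
\[
t\,\EE\dot f_x=-\EE\Big[f_x\sum_Ps_P\Big],\quad
s_P:=1+\frac{J_P}{\epsilon_P}\frac{h'(g_P)}{h(g_P)}\ .
\]
The $s_P$ are independent, with zero mean and bounded variance,
so that $|\EE\dot f_x|=O(t^{-1/2})$.
This is a counting of fluctuations of the Imry-Ma type \cite{imr75}.
Moreover, the $\dot f_x$ are bounded by $c$ and are independent at
distances beyond $O(t)$.
Their spatial mean therefore has variance $O(t/L)$, and we arrive at
our second result,
\begin{equation}
\EE\,|\dot F(t)|\leq\mbox{const}\cdot\big[\,t^{-1/2}+(t/L)^{1/2}\,\big]\ .
\label{chain}
\end{equation}
The constant is independent of $t$, $L$, $J^0$, and $\rho(0)$.
In a long chain, however far from equilibrium it starts,
{\em a macroscopic observable is thus nearly constant on each late time
window that is short compared to $\sqrt t$}, as long as $t\leq\sqrt L$.

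For local observables, the extension of (\ref{main1}) to preparations
with an extensive excess free energy remains open.
So do the case $\beta=0$, where our proof of (\ref{struct}) fails,
the case of a range $R$ that stays fixed as $\eta\to0$,
and an explicit bound on $T_*$.

\begin{thebibliography}{99}
\bibitem{fcont}
For $V=\lambda P^{(n)}$ one has
$\omega^V(X)=\omega(\Gamma^\dagger X\Gamma)/\omega(\Gamma^\dagger\Gamma)$,
where $\Gamma$ is the Dyson series in the operators $\alpha_{is}(V)$,
$0\leq s\leq\beta/2$ \cite{bra,der03}.
By (\ref{smooth}), this series converges uniformly for bounded $\lambda$,
and $\Gamma$ is norm continuous in $(J,\lambda)$.
So $\omega^V(X)$ is continuous in $(J,\omega,\lambda)$.
The two relative entropies between $\omega^V$ and $\omega^W$ add up to
$\beta(\omega^V-\omega^W)(W-V)$ \cite{der03}.
Pinsker's inequality then gives
$\|\omega^V-\omega^W\|\leq\beta\|V-W\|$.
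By (\ref{smooth}), the limit $n\to\infty$ is therefore uniform.
\bibitem{fmeas}
The set of pairs satisfying (\ref{hf}) is a Borel set.
Indeed, (\ref{hf}) says that the compression of $K$ to each eigenspace is
a scalar. This is equivalent to $\Pi(K\otimes1-1\otimes K)\Pi=0$, where
$\Pi=\sum_\nu\Pi_\nu\otimes\Pi_\nu$ is the strong limit of
$\overline{e^{it\LL}\otimes e^{-it\LL}}$.
It suffices to test this on the countably many vectors
$X_1\Omega\otimes X_2\Omega$ with $X_1,X_2$ Pauli strings or the identity.
These matrix elements are pointwise limits of continuous functions on
$\XX$, since (\ref{mod}) and (\ref{smooth}) give
$\langle X\Omega,\CC P\CC\,Y\Omega\rangle
=\lim_n\omega(X^\dagger Y\alpha_{i\beta/2}(P^{(n)}))$,
uniformly on $\XX$.
The weight $w_y$ used below is also a Borel function: it is the atomic
mass, away from zero, of a weakly continuous family of measures.
\bibitem{fwie}
The states $\rho=\langle Y\Omega,\cdot\,Y\Omega\rangle$ with $Y$ in the
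commutant of $M$ are norm dense among the normal states.
For them, $\rho(\alpha_t(X))=\langle Y^\dagger Y\Omega,e^{it\LL}X\Omega\rangle$.
By (\ref{noev}) and Wiener's theorem,
$\overline{|\rho(\alpha_t(X))-\rho(X_0)|^2}\to0$ as $T\to\infty$, where
$X_0\in M_0$ is the infinite-time average of $X$.
This extends to all normal states by density.
\bibitem{fusc}
Let finite measures converge weakly, and take an almost optimal interval
for each. Along a subsequence, the intervals either escape to infinity,
where their weight vanishes by tightness, or converge to a closed interval
$I$. In the second case the upper limit of their weights is at most the
limiting measure of any closed neighborhood of $I$, and hence of $I$.
\end{thebibliography}

\end{document}
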